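# Fisher–Hartwig asymptotics and multiplicative chaos for β-ensembles on the real line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fisher–Hartwig formula, with its exact constant, for β-ensembles on the real line. It holds for every β > 0 and every regular analytic potential, with any number of cuts, and for root and jump singularities in the bulk at macroscopic or mesoscopic distances. In particular, the log-determinant of the Gaussian β-ensemble converges mod-Gaussian for every β. In the one-cut case we deduce that positive powers of the modulus of the characteristic polynomial, and exponentials of the counting function, converge to Gaussian multiplicative chaos in the whole subcritical phase.

## 1. Introduction

### 1.1 Setting

Fix $\beta>0$ and consider the law on $\mathbb R^N$ proportional to
$$\prod_{i<k}|\lambda_i-\lambda_k|^\beta\prod_i e^{-\beta NV(\lambda_i)/2}\,d\lambda_i .\tag{1}$$
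We assume that $V$ is *regular*:

- $V$ is real analytic. For large $|x|$, $V(x)\ge(2+\varepsilon)\log|x|$ and $|V'(x)|\le C|x|V(x)$.
- The equilibrium measure $\mu=\rho\,dx$ is supported on a finite union $\Sigma$ of disjoint intervals, called cuts. On each cut $[p,p']$, $\rho$ is $\sqrt{(x-p)(p'-x)}$ times a positive analytic function.
- The function $\zeta(x)=V(x)/2-\int\log|x-y|\,d\mu(y)-\text{const}$, normalized to vanish on $\Sigma$, is positive off $\Sigma$.

The bulk $B$ is the interior of $\Sigma$. The Gaussian β-ensemble (GβE) is $V=2x^2$. Put
$$p_N(z)=\prod_i(z-\lambda_i),\qquad \nu=\sum_i\delta_{\lambda_i}-N\mu,\qquad S(h)=\int h\,d\nu .$$
Let $\mathcal C$ be the class of smooth real $h$ with $|h|\le C(1+|V|)$. A family in $\mathcal C$ is *bounded* if this $C$ is uniform and each derivative is locally uniformly bounded.

If there are several cuts, we let $N\to\infty$ along any sequence for which $N\mu(\text{cut})$ converges modulo 1 for every cut. Shcherbina [Sh1, Theorems 1 and 2] computed the limit
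$$\Omega(h)=\lim_N\log\mathbb E e^{S(h)}\tag{2}$$
explicitly, uniformly on $C^6$-bounded sets of compactly supported $h$. It is continuous in $h$, and Lemma 4 extends it to $\mathcal C$. For several cuts it contains a theta function. For $\Sigma=[-1,1]$,
$$\Omega(h)=\tfrac12\sigma(h,h)+(\tfrac\beta2-1)\sigma(h,\log\rho),\qquad \sigma(g,h)=\frac1{2\beta}\sum_{k\ge1}kg_kh_k,\tag{3}$$
where $h(\cos\theta)=h_0/2+\sum_k h_k\cos k\theta$.

The Fisher–Hartwig problem is to extend (2) to singular $h$. For $\operatorname{Im}z\ge0$ set
$$f_{z,\gamma,\delta}(x)=\gamma\log|z-x|+\delta\arg(z-x)=a\log(z-x)+b\log(\bar z-x),$$
with $a=(\gamma-i\delta)/2$ and $b=(\gamma+i\delta)/2$. For real $z$ we take limits from $\operatorname{Im}z>0$, so that $\arg(z-x)=\pi\mathbf 1_{x>z}$. With $s=(\gamma^2+\delta^2)/(2\beta)$ and $c_k=1+k\beta/2$, define
$$C_\beta(\gamma,\delta)=\lim_{N\to\infty}N^{-s}\prod_{k=0}^{N-1}\frac{\Gamma(c_k)\Gamma(c_k+\gamma)}{\Gamma(c_k+a)\Gamma(c_k+b)} .\tag{4}$$
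The limit exists by Stirling's formula. Closed forms are given in [DHR].

### 1.2 Results

Fix $m\ge1$, real numbers $\gamma_j,\delta_j$, and $f_0\in\mathcal C$. Let $z_j=E_j+i\eta_j$, $1\le j\le m$, with $E_j$ in a fixed compact subset of $B$ and $0\le\eta_j\le1$. These points may depend on $N$. The set $\mathcal S=\{j:\eta_j=0\}$ is fixed, and $\gamma_j>-1$ for $j\in\mathcal S$. Put
$$f=f_0+\sum_{j=1}^mf_{z_j,\gamma_j,\delta_j}.$$
Let $f^{[N]}\in\mathcal C$ be obtained by replacing $z_j$ with $E_j+i/(4\pi N\rho(E_j))$ for each $j\in\mathcal S$. We write $a_j,b_j,s_j$ for the values of $a,b,s$ at $(\gamma_j,\delta_j)$.

**Theorem 1.**

**(a)** Suppose $N\eta_j\to\infty$ for $j\notin\mathcal S$, and $N|E_j-E_k|\to\infty$ for distinct $j,k\in\mathcal S$. Then
$$\mathbb Ee^{S(f)}=(1+o(1))\,e^{\Omega(f^{[N]})}\prod_{j\in\mathcal S}C_\beta(\gamma_j,\delta_j).$$

**(b)** Suppose $\sum_{j\in\mathcal S}\max(-\gamma_j,0)<1$. There is $L_0$ such that $\log\mathbb Ee^{S(f)}=\Omega(f^{[N]})+O(1)$ for large $N$, uniformly over all positions with $\eta_j\ge L_0/N$ for $j\notin\mathcal S$. No separation is required.

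**(c)** Suppose all $\eta_j=0$, the $E_j$ are fixed and distinct, and $f_0$ is analytic on $B$. Then $N^{-\sum s_j}\mathbb Ee^{S(f)}$ converges locally uniformly for complex $\gamma_j$ with $\operatorname{Re}\gamma_j>-1$.

**Corollary 2.** Let $\Sigma=[-1,1]$ and $\log\bar\rho=\frac1\pi\int_0^\pi\log\rho(\cos\theta)\,d\theta$. For distinct $E_j\in(-1,1)$, locally uniformly in $\operatorname{Re}\gamma_j>-1$,
$$\begin{aligned}\mathbb E\prod_j|p_N(E_j)|^{\gamma_j}\sim{}&\prod_jC_\beta(\gamma_j,0)\,e^{\gamma_jN\int\log|E_j-x|d\mu(x)}\,(\pi N\rho(E_j))^{\gamma_j^2/2\beta}\Big(\frac{\rho(E_j)}{\bar\rho}\Big)^{\gamma_j(\frac1\beta-\frac12)}\\&\times\prod_{j<k}|2(E_j-E_k)|^{-\gamma_j\gamma_k/\beta}.\end{aligned}$$

For the GβE, this says that $Y_N=\log|p_N(E)|-N(E^2-\frac12-\log2)$ converges mod-Gaussian on $\operatorname{Re}\gamma>-1$. The parameters are $t_N=\beta^{-1}\log N$, and the limiting function is
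$$\psi(\gamma)=C_\beta(\gamma,0)\big(2\sqrt{1-E^2}\big)^{\gamma^2/2\beta+\gamma(1/\beta-1/2)}.$$
Hence, by [FMN, Theorem 4.2.1], $\mathbb P(Y_N\ge xt_N)\sim\psi(x)e^{-t_Nx^2/2}/(x\sqrt{2\pi t_N})$ for every $x>0$.

**Theorem 3.** Let $\Sigma=[-1,1]$, $\gamma>-1/2$ and $0<\gamma^2+\delta^2<2\beta$. Put $X_N(z)=S(f_{z,\gamma,\delta})$. Let $X$ be the centered Gaussian field on $\operatorname{Im}z>0$ with covariance $\sigma(f_{z,\gamma,\delta},f_{z',\gamma,\delta})$. Then, in law for the vague topology on $(-1,1)$,
$$\frac{e^{X_N(x)}}{\mathbb Ee^{X_N(x)}}\,dx\ \longrightarrow\ \lim_{\eta\downarrow0}\frac{e^{X(x+i\eta)}}{\mathbb Ee^{X(x+i\eta)}}\,dx .$$
The right side is the Gaussian multiplicative chaos of $X$.

We do not treat edge singularities or complex $\delta_j$, and we obtain no rate of convergence.

### 1.3 Previous work

For $\beta=2$, Fisher–Hartwig asymptotics on the line were proved by Riemann–Hilbert methods. See Krasovsky [Kr] for the GUE, [BWW, Ch] for one cut, and [CFWW] for several cuts. Convergence to chaos was known for $\beta=2$ [BWW, CFLW], and for $\beta=1,4$ in the Gaussian case with restricted exponents [Ki].

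For general $\beta$ on the *circle*, the formula was conjectured by Forrester and Frankel [FF]. It was recently proved by Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN]. Uniform upper bounds are in [AN], and convergence to chaos is due to Lambert and Najnudel [LN]. These proofs use independent Verblunsky coefficients, which have no analogue for a general potential.

For general $\beta$ on the *line*, exact asymptotics were available for even integer powers in the classical ensembles [SF]. Central limit theorems are in [BMP, ABZ]. Dal Borgo, Hovhannisyan and Rouault [DHR] proved mod-Gaussian convergence for the determinants of several β-ensembles and left the GβE open. Lambert and Paquette [LP] described the GβE characteristic polynomial in distribution. They conjectured that its normalized Mellin transform at one bulk point converges, with the circular constant. Corollary 2 settles both questions. To our knowledge, Theorems 1 and 3 are new for general $\beta$ even for the GβE.

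### 1.4 Method

One change of variables removes all scales above $L/N$, with an error that vanishes as $L\to\infty$. Ergodicity of $\mathrm{Sine}_\beta$ shows that the remaining microscopic factors are independent and universal. Their value can then be read off from the circular ensemble.

Several ideas are borrowed:

- changes of variables in log-gases, from [Jo, Sh2, BFG, BLS];
- localizing singularities and comparing with a solvable case, from [BF];
- the proof of the local law, from [BMP];
- the proof of translation invariance, from Pfister [Pf];
- the complex deformation, from McBryan and Spencer [MS];
- the barrier argument for chaos, from Berestycki [Be].

## 2. A priori bounds

Besides (1) we use the *Cauchy model*. This is the circular β-ensemble in the coordinate $x=\tan(\theta/2)$. It has the form (1) with $V=\log(1+x^2)$ and an extra one-body factor $e^{-W}$, where $W=(1-\beta/2)V$. Here $\rho=1/(\pi(1+x^2))$, $B=\mathbb R$, and $\mathcal C$ consists of the functions that are smooth on the circle.

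We use two known facts about this model.

- The limit (2) holds uniformly on bounded families, with $\Omega(h)=\frac2\beta\sum_{k\ge1}k|\hat h_k|^2$ ([Jo], [La, Theorem 1.2]).
- With $\mathcal P(w)=\prod_k(1-we^{-i\theta_k})$, Morris's integral says that $\mathbb E\exp\big(a\log\mathcal P(1)+b\,\overline{\log\mathcal P(1)}\big)$ equals the finite product in (4).

Set $W=0$ in model (1). Sections 2–5 apply to both models. In both, $V'/2=\pi H\rho$ on $B$, where $Hu(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{u(y)}{x-y}dy$.

Fix compact sets $J_0\subset\operatorname{int}J$ and $J\subset B$, each with one interval per component of $B$, such that the $E_j$ stay in a compact subset of $\operatorname{int}J_0$. Throughout, $N$ is large and $\|\cdot\|_q$ is the $L^q(\mathbb P)$ norm, $q\ge1$. Constants do not depend on $N$, $q$, or the positions of the points. Define
$$U(z)=\int\log(z-x)\,d\mu(x),\qquad G(z)=\int\log(z-x)\,d\nu(x),$$
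$$D(x)=\nu((-\infty,x])=-\tfrac1\pi\operatorname{Im}G(x),$$
$$Z_E=1+\frac{|G'(E+i/N)|}N,\qquad T_E=\sum_i\log_+\frac1{N|\lambda_i-E|}.$$
Taking the imaginary part of $G'$ gives $\sum_i(1+N^2(\lambda_i-E)^2)^{-1}\le CZ_E$. Also
$$\log(t+i0)-\log(t+i)+\frac i{t+i}=-\log_+\frac1{|t|}+O\Big(\frac1{1+t^2}\Big).$$
Integrating against $\nu$ with $t=N(E-x)$ gives, for all real $E$,
$$G(E)=G(E+i/N)-T_E+O(Z_E).\tag{5}$$

**Lemma 4.** Let $I\subset B$ be a compact interval.

1. The limit (2) holds uniformly on bounded families in $\mathcal C$.
2. $\sup_x\|D(x)\|_q\le C(\sqrt q+\sqrt N)\log^2N$.
3. There is $\eta_0>0$ such that $\|G'(E+i\eta)\|_q\le C\sqrt q\,(\eta^{-1}+N^{1/3})$ for $E\in I$ and $0<\eta\le\eta_0$.
4. $\|D(x)-D(y)\|_q\le C\sqrt q\,(1+N|x-y|)^{1/3}$ for $x,y\in I$.

*Proof of 1 and 2.* In the Cauchy model, $\pi D(x)$ is a difference of two values of $\operatorname{Im}\log\mathcal P$. Morris's formula gives $\mathbb Ee^{\delta\operatorname{Im}\log\mathcal P(1)}\le e^{C\delta^2\log N}$ for all real $\delta$, and 2 follows.

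For model (1), put
$$\mathcal E=-\iint\log|x-y+i/N|\,d\nu\,d\nu=\int_0^\infty e^{-t/N}|\hat\nu(t)|^2\frac{dt}t .$$
Expand the Hamiltonian around $N\mu$. Since $\rho$ is bounded,
$$-\sum_{i\ne k}\log|\lambda_i-\lambda_k|+N\sum_iV(\lambda_i)\ge N^2\mathcal I+2N\sum_i\zeta(\lambda_i)+\mathcal E-CN\log N,$$
where $\mathcal I$ is the equilibrium energy. Jensen's inequality with respect to $\mu^{\otimes N}$ bounds the partition function below by $e^{-\beta N^2\mathcal I/2-CN}$. Hence
$$\mathbb E\exp\Big(\tfrac\beta2\mathcal E+\tfrac\beta2N\sum_i\zeta(\lambda_i)\Big)\le e^{CN\log N}.\tag{6}$$

If $h\in\mathcal C$ vanishes near $\Sigma$, then $|h|\le C\zeta$. So (6) and Jensen's inequality give $\mathbb Ee^{p|S(h)|}\le N^{Cp}$ for fixed $p$. The probability that some particle lies outside a fixed neighborhood of $\Sigma$ is at most $e^{-cN}$ (see [Sh1, §3]). Thus $e^{S(h)}\to1$ in every $L^p$, which proves 1.

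By Cauchy–Schwarz in Fourier space, $|G'(E+i\eta)|\le\sqrt{\mathcal E}/\eta$ for $\eta\ge1/N$. Let $\Sigma\subset(-R,R)$. Integrate $G'$ up to height 1, across, and down again, and use (5). This gives $|D(x)-D(-R)|\le C(1+\sqrt{\mathcal E}\log N)$ for $|x|\le R$. For $|x|\ge R$ we have $|D(x)|\le\min(N,C\sum\zeta(\lambda_i))$. Now (6) gives 2.

*Proof of 3.* Let $z=E+i\eta$. Since $|G'(z)|\le2N/\eta$, we may assume that $q\le N^2$ and that $q$ is an integer. Set
$$y_i=\frac1{z-\lambda_i},\quad P=\sum_i y_i,\quad M=N+|P|,\quad v(x)=\frac{V'(z)-V'(x)}{z-x},$$
$$A=\big(P-NU'(z)\big)\big(P-NV'(z)+NU'(z)\big).$$
The first factor of $A$ is $G'(z)$. For small $\eta_0$ the second has imaginary part at most $-cN$, and the two factors differ by $O(N)$. Hence
$$|G'(z)|\le C\min(|A|/N,|A|^{1/2}),\qquad M\le C(N+|A|^{1/2}).$$

By 1, $\|S(v)\|_{2q}\le Cq$. By 2, together with (6) for the part of $v$ away from $\Sigma$ in model (1), we also have $\|S(v)\|_{2q}\le C(\sqrt q+\sqrt N)\log^2N$. The two bounds imply $\|S(v)\|_{2q}\le C\sqrt qN^{1/3}$.

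The equilibrium equation gives $U'(z)^2-V'(z)U'(z)+\int v\,d\mu=0$. Integration by parts therefore yields, for smooth bounded $\Psi$ with bounded gradient,
$$\mathbb E\Big[\Big(\tfrac\beta2A+\tfrac\beta2NS(v)+(1-\tfrac\beta2)\sum y_i^2-\sum W'(\lambda_i)y_i\Big)\Psi\Big]=-\mathbb E\sum y_i\partial_i\Psi .$$
We have $\sum|y_i|^2\le M/\eta$, $|\sum W'(\lambda_i)y_i|\le CN/\eta$ and $\sum|y_i||\partial_iA|\le CM^2/\eta^2$. Take $\Psi=A^{q-1}\bar A^q$ and apply Hölder's inequality:
$$\|A\|_{2q}^2\le C\|A\|_{2q}\big(\|M\|_{2q}/\eta+N\|S(v)\|_{2q}\big)+Cq\|M\|_{2q}^2/\eta^2 .$$
With $\tau=\sqrt q(\eta^{-1}+N^{1/3})$ this gives $\|A\|_{2q}\le C(N\tau+\tau^2)$. Hence $\|G'(z)\|_q\le C\tau$.

*Proof of 4.* We may assume $|x-y|\le\eta_0$. Use (5), and integrate the bound 3 from $x+i/N$ up to height $\max(|x-y|,1/N)$, across, and down to $y+i/N$. ∎

The next lemma handles negative exponents.

**Lemma 5.** Let $0<t<1$, and let $x_1,\dots,x_m\in J_0$ have mutual distances at least $6/N$. Then $\mathbb E\exp(t\sum_jT_{x_j})\le C$.

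*Proof.* Write $T=\sum T_{x_j}$ and $Z=\sum Z_{x_j}$. By Lemma 4, $\mathbb Ee^{cZ^2}\le C$.

Choose $t<t'<1$. Let $\varphi$ be continuous, supported in $[-2,2]$, and $C^1$ off the origin, with $\varphi'(y)=|y|^{-t'}$ for $0<|y|\le1$. For small $\varepsilon$, the map
$$x\mapsto x+\frac\varepsilon N\sum_j\varphi(N(x-x_j))$$
is increasing. Applying it to every particle gives $\mathbb Ee^\Lambda=1$, where $e^\Lambda$ is the ratio of densities times the Jacobian.

Call a particle *near* if it lies within $3/N$ of some $x_j$, and *far* otherwise. There are $O(Z)$ near particles, and far particles do not move. The contributions to $\Lambda$ are as follows.

- The Jacobian contributes at least $t'T-C_\varepsilon Z$, and the potential contributes $O(Z)$.
- Each pair of near particles contributes at least $-C\varepsilon$.
- A particle $\lambda_i$ within $2/N$ of $x_j$ and a far particle $\lambda_k$ contribute
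$$\beta\varepsilon\,\varphi(N(\lambda_i-x_j))\operatorname{Re}\frac1{N(x_j-\lambda_k)+i}+O\Big(\frac\varepsilon{1+N^2(x_j-\lambda_k)^2}\Big).$$
The sum of this over far $\lambda_k$ is $O(\varepsilon Z)$.

Hence $\Lambda\ge t'T-C\varepsilon Z^2-C_\varepsilon Z$. By Hölder's inequality,
$$\mathbb Ee^{tT}\le\Big(\mathbb E\exp\big(\tfrac t{t'-t}(C\varepsilon Z^2+C_\varepsilon Z)\big)\Big)^{1-t/t'},$$
which is bounded when $\varepsilon$ is small. ∎

## 3. The change of variables

Let $2\le L\le N$ and $x_1,\dots,x_m\in J_0$. Constants in this section do not depend on $L$. Put
$$d(x)=L/N+\min_j|x-x_j|,\qquad r(x,y)=d(x)+d(y)+|x-y|.$$
For functions of one and two variables, define the pointwise quantities
$$[\varphi]=|\varphi|+d|\varphi'|,\qquad[K]=\sum_{k,l\in\{0,1\}}d(x)^kd(y)^l\,|\partial_x^k\partial_y^lK| .$$
Both are submultiplicative.

Call a random variable $R$ *negligible* if $\|R\|_q\le CqL^{-1/60}$ for all $q\geq 1$. Expanding the exponential then gives
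$$\|e^{|R|}-1\|_q\le CqL^{-1/60}\qquad(1\le q\le cL^{1/60}).\tag{7}$$

**Lemma 6.** If $[\varphi]\le C(Nd)^{-0.95}$, then $S(\varphi)$ is negligible. If $[K]\le C(Nr)^{-0.95}$ and $K=0$ on $J^c\times J^c$, then $\iint K\,d\nu\,d\nu$ is negligible.

*Proof.* Let $\bar D(x)$ be the average of $D$ over $[x,x+\kappa d(x)]$, for a small fixed $\kappa$. Almost everywhere,
$$\kappa d\,\bar D'=(1+\kappa d')\big(D(x+\kappa d)-\bar D\big)-(D-\bar D).$$
Put $Y=|D-\bar D|+d|\bar D'|$. By Lemma 4, $\|Y(x)\|_q\le C\sqrt q\,(Nd)^{1/3}$ on $J$, and $\|Y(x)\|_q\le C\sqrt qN^{3/5}$ everywhere.

Integration by parts gives $S(\varphi)=-\int\varphi'(D-\bar D)+\int\varphi\bar D'$. Applying this once, or once in each variable,
$$|S(\varphi)|\le\int[\varphi]Y\frac{dx}{d(x)},\qquad\Big|\iint K\,d\nu\,d\nu\Big|\le\iint[K]\,Y(x)Y(y)\frac{dx\,dy}{d(x)d(y)} .$$
For $\theta>0$ we have $\int(Nd)^{-\theta}dx/d\le CL^{-\theta}$. Moreover, $\int_J(Nd)^{1/3}dx/d\le CN^{1/3}$, and $d\ge c(1+|x|)$ off $J$. The first claim follows.

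For the second claim, use $r\ge\sqrt{d(x)d(y)}$ on $J\times J$. On $J\times J^c$ use $r\ge d(y)$, which gives $CqN^{1/3+3/5-0.95}=CqN^{-1/60}$. ∎

Now let $\xi$ be smooth, possibly complex-valued, and supported in $J$, with
$$|\xi^{(k)}|\le C_0d^{-k}\qquad(k=1,2,3).\tag{8}$$
Then $|\xi|\le C\log N$. For $L$ large in terms of $C_0$, define
$$\Phi(x)=x+\frac{\xi(x)}N,\qquad u=\xi\rho,\qquad\Delta(x,y)=\frac{\xi(x)-\xi(y)}{x-y},\qquad K=\log\Big(1+\frac\Delta N\Big),$$
$$\Lambda_\xi=\beta\sum_{i<k}K(\lambda_i,\lambda_k)+\sum_i\Big(\log\Phi'-\tfrac{\beta N}2(V\circ\Phi-V)-(W\circ\Phi-W)\Big)(\lambda_i).$$
For real $\xi$, changing variables gives
$$\mathbb E\,\Psi(\lambda)=\mathbb E\big[\Psi(\Phi(\lambda))e^{\Lambda_\xi}\big].\tag{9}$$

**Lemma 7.** We have $\Lambda_\xi=-\beta\pi S(Hu)+Q(\xi)+R$, where $R$ is negligible and $Q=Q_1+Q_2$ with
$$Q_1(\xi)=\int\big((1-\tfrac\beta2)\xi'-W'\xi\big)d\mu,\qquad Q_2(\xi)=-\frac\beta4\Big(\iint\Delta^2d\mu\,d\mu+\int V''\xi^2d\mu\Big).$$

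*Proof.* We first show that
$$[\Delta]\le C\log(Nr)/r.\tag{10}$$
If $|x-y|\le\frac12\max(d(x),d(y))$, then $d\asymp r$ between $x$ and $y$, and we use $\Delta=\int_0^1\xi'(tx+(1-t)y)\,dt$. Otherwise $|x-y|\ge r/5$. In that case we differentiate the quotient and use $|\xi(x)-\xi(y)|\le C\log(Nr)$.

Put $\epsilon=(Nr)^{-0.99}$. By (10) and submultiplicativity,
$$[K]\le C\epsilon,\qquad[K-\Delta/N]\le C\epsilon^2,\qquad|K-\Delta/N+\Delta^2/(2N^2)|\le C\epsilon^3 .$$
Since $r\ge d(x)+|x-y|$,
$$N\int\epsilon^2dy\le C(Nd(x))^{-0.98},\qquad N^2\iint\epsilon^3dx\,dy\le CL^{-0.97}.$$

Complete the double sum in $\Lambda_\xi$ using $K(x,x)=\log\Phi'(x)$. The coefficient of $\log\Phi'$ becomes $1-\beta/2$. Substitute $\sum\delta_{\lambda_i}=N\mu+\nu$ and sort the terms by their degree in $\nu$.

- The quadratic term $\frac\beta2\iint K\,d\nu\,d\nu$ is negligible by Lemma 6.
- The linear term is $S$ applied to $\beta\int\Delta(\cdot,y)d\mu(y)-\frac\beta2V'\xi=-\beta\pi Hu$, plus $S(\varphi)$ for a remainder $\varphi$. The bounds above and Taylor's formula for $V$ and $W$ give $[\varphi]\le C(Nd)^{-0.95}$, so $S(\varphi)$ is negligible.
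- In the constant term, the part of order $N$ is $\frac{\beta N}2(\iint\Delta\,d\mu\,d\mu-\int V'\xi\,d\mu)=0$. The next order is $Q(\xi)$. The remainder is $O(L^{-0.97}+N^{-1}\log^3N)$. ∎

Fix $g\in\mathcal C$ and a real $\xi\in C_c^\infty(J)$, and put $h=g-\beta\pi Hu$. Apply (9) to $e^{S(g)}$, use Lemmas 6 and 7 with $L=N$, and let $N\to\infty$. This gives the deterministic identity
$$\Omega(g)-\Omega(h)=\int g'u\,dx+Q(\xi).\tag{11}$$
Adding the same identity for the pair $(h,-\xi)$ gives $Q_2(\xi)=-\frac{\beta\pi}2\int(Hu)'u\,dx$. By bilinearity this last formula holds for complex $\xi$ too.

We now choose $\xi$. In the Cauchy model we only need $m=1$ and $f_0=-f_{i,\gamma_1,\delta_1}$, a choice for which the function $g$ below belongs to $\mathcal C$.

**Lemma 8.** Fix $\chi\in C_c^\infty(J)$ equal to 1 near $J_0$. For $z_j\in J_0+i(0,1]$ set
$$g=f_0+\sum_jf_{z_j,\gamma_j,\delta_j},\qquad u=\frac\chi{\beta\pi}\sum_j\big(\gamma_j\arg(z_j-x)-\delta_j\log|z_j-x|\big),$$
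and put $\xi=u/\rho$ and $h=g-\beta\pi Hu$. Then $h$ stays in a bounded family of $\mathcal C$, and
$$\int g'u\,dx+Q(\xi)=-\frac2\beta\sum_{j,k}a_jb_k\log(z_j-\bar z_k)+c(z),\tag{12}$$
where $c$ extends continuously to $(J_0+i[0,1])^m$. The quantity $\Omega(g)$ has the same form, with a different continuous $c$. Formula (12) and the boundedness of $\operatorname{Re}h$ also hold locally uniformly for complex $\gamma_j$.

*Proof.* We have $\beta\pi u=\chi\sum_j\big(-ia_j\log(z_j-x)+ib_j\log(\bar z_j-x)\big)$. Let $\ell(x)=\log(z_j-x)$, which is holomorphic in the lower half-plane. Where $\chi=1$, Plemelj's formula gives
$$\ell(x)+iH(\chi\ell)(x)=\frac i\pi\int\frac{\chi(y)\ell(y)}{x+i0-y}\,dy .$$
Move the part of the contour on which $\chi=1$ to a fixed arc in the lower half-plane. This shows that, near $J_0$, all derivatives of the left side are continuous in $z_j$ up to the real axis. Away from $J_0$ the same holds for each term separately, and $H(\chi\ell)$ is analytic at infinity. The conjugate terms are treated in the same way. So $h$ is bounded in $\mathcal C$ and depends continuously on $z$ up to the real axis.

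The left side of (12) equals $\frac12\int g'u+\frac12\int h'u+Q_1(\xi)$. The last two terms and $\int f_0'u$ are continuous, because $u$ is continuous in $L^1$.

Expand the rest of $\int g'u$ and move the contours in the same way. Terms whose two singularities lie in the same half-plane are continuous. For the other terms, the residue theorem gives
$$\int\chi(x)\frac{\log(\bar z_k-x)}{x-z_j}\,dx=2\pi i\log(\bar z_k-z_j)+\text{a continuous function},$$
together with the conjugate formula. Summing proves (12). The claim about $\Omega(g)$ follows from (11). ∎

## 4. Independence of the microscopic limits

We normalize $\mathrm{Sine}_\beta$ to have intensity one, and use three known facts.

- It is the local limit of the GβE at any sequence of points in a compact subset of $(-1,1)$ [VV].
- It is the local limit of the circular β-ensemble [KS, Na].
- It is stationary and ergodic under translations. In fact it is tail trivial [AS, Theorem 1.1].

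**Proposition 9.** Let $x_j=x_j(N)\in J_0$ satisfy $N|x_j-x_k|\to\infty$ for $j\ne k$, and let $h_N$ be bounded in $\mathcal C$. Put $\Pi_j=\{N\rho(x_j)(\lambda_i-x_j)\}_i$. Then $(\Pi_1,\dots,\Pi_m,S(h_N))$ is tight. In every subsequential limit the coordinates are independent, and each $\Pi_j$ is $\mathrm{Sine}_\beta$.

*Proof.* Tightness follows from Lemma 4.

*Step 1: every limit law is invariant under translating $\Pi_1$ alone.* Let $\theta$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Fix $t\in\mathbb R$ and put
$$\xi(x)=\frac t{\rho(x_1)}\,\theta\Big(\frac{\log|N\rho(x_1)(x-x_1)|}{\log L}\Big).$$
This satisfies (8) for the single point $x_1$. The radial extension of $\xi$ to the half-plane has Dirichlet energy $O(1/\log L)$. By the trace inequality, $\iint\Delta^2dx\,dy=O(1/\log L)$. Thus $Q_2(\xi)\to0$ as $N\to\infty$ and then $L\to\infty$.

Let $p_\pm=e^{\Lambda_{\pm\xi}}$, so that $\mathbb Ep_\pm=1$. By Lemma 7 the linear terms cancel in the product $p_+p_-$. Hence $\sqrt{p_+p_-}\to1$ in $L^1$, and so $\mathbb E(\sqrt{p_+}-\sqrt{p_-})^2\to0$. It follows that $p_+\to1$ in probability, and then in $L^1$. By (9), the laws of $\lambda$ and $\Phi(\lambda)$ become close in total variation.

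On any fixed window, $\Phi$ eventually translates $\Pi_1$ by $t$ and leaves the other $\Pi_j$ unchanged. For fixed $L$ it changes $S(h_N)$ by $O(1/N)$ in probability. This proves the invariance.

*Step 2: every limit law of $\Pi_1$ is absolutely continuous with respect to $\mathrm{Sine}_\beta$.* In the Cauchy model the limit is $\mathrm{Sine}_\beta$ itself, so consider model (1). Along a subsequence, $x_1$ lies in a fixed cut $\Sigma_1$. Put $p=\mu(\Sigma_1)$.

Let $\psi$ be the increasing map carrying the semicircle law $\mu_{sc}$ on $[-1,1]$ to $p^{-1}\mu|_{\Sigma_1}$. Both densities are square roots times positive analytic functions. So $\psi$ extends to an analytic diffeomorphism on a closed neighborhood $I$ of $[-1,1]$, with $\psi(I)$ disjoint from the other cuts.

Condition on the particles outside $\psi(I)$, and let $n$ be the number inside. Put
$$\nu_1=\sum_{\lambda_i\in\psi(I)}\delta_{\psi^{-1}(\lambda_i)}-n\mu_{sc},\qquad k(x,y)=\log\frac{\psi(x)-\psi(y)}{x-y},$$
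$$V_1=\frac1p\Big(V-2\int_{\Sigma\setminus\Sigma_1}\log|\cdot-y|\,d\mu(y)\Big),\qquad\varphi_N=\beta\int_{\psi(I)^c}\log|\cdot-y|\,d\nu(y)+\tfrac\beta2(n-Np)V_1 .$$
Let $\mathbb P'$ be the law that keeps the outside particles and resamples the points $\psi^{-1}(\lambda_i)$ from the $n$-particle GβE conditioned to lie in $I$. Then $d\mathbb P/d\mathbb P'=e^{\mathcal T}/\mathbb E'[e^{\mathcal T}\mid\text{outside}]$, where
$$\mathcal T=\tfrac\beta2\iint k\,d\nu_1d\nu_1+\int\big((1-\tfrac\beta2)\log\psi'+\varphi_N\circ\psi\big)d\nu_1 .$$
There is no linear term of order $n$. Indeed, the function $\int k(x,y)d\mu_{sc}(y)-\frac12V_1(\psi(x))+x^2$ is constant on $[-1,1]$ by the two equilibrium equations, and hence on $I$ by analyticity.

With probability tending to one, all particles lie in any prescribed neighborhood of $\Sigma$, so smooth cutoffs may be inserted. By (2), $\|S(h)\|_2\le C\|h\|_{C^6}$ for $h$ with fixed compact support, both for (1) and for the GβE. Expanding in Fourier series, we find that under both $\mathbb P$ and $\mathbb P'$:

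- $n-Np$ is tight;
- $\nu_1$ is tight in a negative Sobolev space;
- $\varphi_N$ is tight in every $C^l(\psi(I))$.

Thus $\mathcal T$ is tight under both laws. Tightness under $\mathbb P'$ bounds $\mathbb E'[e^{\mathcal T}\mid\text{outside}]$ below in probability, so $d\mathbb P/d\mathbb P'$ is tight under $\mathbb P$. Hence for each $\varepsilon>0$ there is $C_\varepsilon$ with $\mathbb P(\cdot)\le\varepsilon+C_\varepsilon\mathbb P'(\cdot)$ for large $N$. Under $\mathbb P'$, $\Pi_1$ converges to $\mathrm{Sine}_\beta$. The inequality passes to the limit laws and gives absolute continuity.

*Step 3: conclusion.* In a subsequential limit, let $\Psi\ge0$ be a bounded function of the coordinates other than $\Pi_1$. The measure $\mathbb E[\Psi\mathbf 1_{\Pi_1\in\,\cdot\,}]$ is translation invariant and absolutely continuous with respect to $\mathrm{Sine}_\beta$. By ergodicity it is a multiple of $\mathrm{Sine}_\beta$. So $\Pi_1$ has that law and is independent of the other coordinates. The same holds for each $\Pi_j$. ∎

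## 5. Proof of Theorem 1

Fix a large $L$, and then take $N$ large. Constants are independent of $L$ unless stated otherwise. Put $\eta_j^*=L/(N\rho(E_j))$ for $j\in\mathcal S$, and $\eta_j^*=\eta_j$ otherwise. In the latter case $\eta_j\ge L/N$.

Given real $x_1,\dots,x_m$, define two modifications of $f$:

- $f^\circ$ is obtained by replacing each $z_j$ with $z_j^\circ=x_j+i\eta_j$;
- $g$ is obtained by replacing each $z_j$ with $x_j+i\eta_j^*$.

Let $u,\xi,h$ be associated with $g$ by Lemma 8. Then (8) holds with $C_0$ independent of $L$.

The map $(x_j)\mapsto(E_j-\xi(x_j)/N)$ is continuous and preserves a cube of side $C\log N/N$ centered at $(E_j)$. By Brouwer's theorem we can choose the $x_j$ so that
$$\Phi(x_j)=E_j\quad\text{for all }j.\tag{13}$$
In particular, $E_j-E_k=(x_j-x_k)(1+O(1/L))$.

Write $F=f^\circ-g=\sum_{j\in\mathcal S}F_j$, where
$$F_j(x)=\Theta_j\Big(\frac{x-x_j}{\eta_j^*}\Big),\qquad\Theta_j=f_{0,\gamma_j,\delta_j}-f_{i,\gamma_j,\delta_j}\in L^2(\mathbb R).$$

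### Step 1. Reduction to the microscopic scale

By (13), $f\circ\Phi=f^\circ+\varphi$, where
$$\varphi=f_0\circ\Phi-f_0+\sum_j\Big(a_j\log\big(1+\tfrac{\kappa_j^+}N\big)+b_j\log\big(1+\tfrac{\kappa_j^-}N\big)\Big),\qquad\kappa_j^\pm(x)=\frac{\xi(x_j)-\xi(x)}{x_j\pm i\eta_j-x}.$$
Each $\eta_j$ is either 0 or at least $L/N$. So (10) gives $[\varphi]\le C(Nd)^{-0.99}$, and $S(\varphi)$ is negligible. Integration by parts gives
$$\int\kappa_j^+d\mu=\xi(x_j)U'(z_j^\circ)-\int u'(x)\log(z_j^\circ-x)\,dx,$$
where the case $\eta_j=0$ follows by a limit. Since $U$ is smooth up to $B$,
$$N\big(U(z_j^\circ)-U(z_j)\big)=-\xi(x_j)U'(z_j^\circ)+O(N^{-1}\log^2N).$$
The $b_j$ terms are analogous. On adding, the terms containing $\xi(x_j)$ cancel, and we obtain
$$N\int(f\circ\Phi-f)\,d\mu=-\int f^\circ u'\,dx+O(L^{-0.98}).$$
Now (9) and Lemma 7 give, with $R$ negligible,
$$\mathbb Ee^{S(f)}=\exp\Big(Q(\xi)-\int f^\circ u'\Big)\,\mathbb E\exp\big(S(f^\circ-\beta\pi Hu)+R\big).\tag{14}$$
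Put $\mathcal X=S(F)+S(h)$. By (11), this reads
$$\mathbb Ee^{S(f)}=\exp\Big(\Omega(g)-\Omega(h)-\int Fu'\Big)\,\mathbb Ee^{\mathcal X+R}.$$

### Step 2. Removing the remainder

By (5) and Lemma 4(3), for $N$ large in terms of $L$,
$$\Big\|S(F)+\sum_{j\in\mathcal S}\gamma_jT_{x_j}\Big\|_q\le C\sqrt q\log L .$$
Lemmas 4(1) and 5, with the inequalities of Hölder and Jensen, give a fixed $p_0>1$ such that
$$\log\mathbb Ee^{p_0\mathcal X}\le C\log^2L,\qquad\log\mathbb Ee^{\mathcal X}\ge-C\log L.\tag{15}$$
In case (b) the points need not be separated. There we use Hölder's inequality and the one-point case of Lemma 5, which is where $\sum\max(-\gamma_j,0)<1$ enters.

The function $p\mapsto\log\mathbb Ee^{p\mathcal X}$ is convex. So (15) gives $\|e^{\mathcal X}\|_p\le C\,\mathbb Ee^{\mathcal X}$ for $p=1+1/\log^2L$. By Hölder's inequality and (7),
$$|\mathbb Ee^{\mathcal X+R}-\mathbb Ee^{\mathcal X}|\le CL^{-1/60}\log^2L\;\mathbb Ee^{\mathcal X}.$$
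Therefore
$$\log\mathbb Ee^{S(f)}=\Omega(g)-\Omega(h)-\int Fu'+\log\mathbb Ee^{\mathcal X}+O(L^{-1/100}).\tag{16}$$

### Step 3. Proof of (b)

Fix $L=L_0$ large. Since $|u'|\le C/d$, the functions
$$t\mapsto\eta_j^*\,u'(x_j+\eta_j^*t),\qquad j\in\mathcal S,\tag{17}$$
are bounded in $L^2(\mathbb R)$. Hence $\int Fu'=O(1)$. The terms $\Omega(h)$ and $\log\mathbb Ee^{\mathcal X}$ are bounded by Lemma 8 and (15). Finally, $\Omega(g)-\Omega(f^{[N]})=O(\log L_0)$ by Lemma 8. So (16) proves (b).

### Step 4. Proof of (a), up to the constant

Keep $L$ fixed and let $N\to\infty$. Call a number *universal* if it depends only on $\beta,L,\gamma_j,\delta_j$, and not on the model. We evaluate the terms of (16).

*The integral.* Under the hypotheses of (a), the functions (17) converge pointwise to
$$\frac1{\beta\pi}\frac d{dt}\big(\gamma_j\arg(i-t)-\delta_j\log|i-t|\big).$$
They are bounded in $L^2$, so they also converge weakly. Hence $\int F_ju'$ has a universal limit.

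*The expectation.* Cut $F_j$ off smoothly at distance $M/(N\rho(E_j))$ from $x_j$, where $M\ge L$. Lemma 6, applied with the single point $x_j$ and with $M$ in place of $L$, shows that this changes $S(F_j)$ by $O(LM^{-1/60})$ in $L^2$. The truncated statistic is a function of $\Pi_j$ that is continuous at configurations with no point at 0. Apply Proposition 9 and then let $M\to\infty$. The variables $S(F_j)$ and $S(h)$ are asymptotically independent, and each $S(F_j)$ has a universal limit law. The uniform integrability in (15) now shows that $\log\mathbb Ee^{\mathcal X}-\Omega(h)$ converges to a sum of universal numbers, one for each $j\in\mathcal S$.

*The term $\Omega(g)$.* By Lemma 8, moving the $x_j$ to the $E_j$ changes $\Omega(g)$ by $O(1/L)+o(1)$. Then lowering the heights $\eta_j^*$, $j\in\mathcal S$, by the factor $4\pi L$ changes the off-diagonal terms of (12) by $o(1)$. Hence
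$$\Omega(g)=\Omega(f^{[N]})-\sum_{j\in\mathcal S}s_j\log(4\pi L)+O(1/L)+o(1).$$

We have found numbers $c_L(\gamma,\delta)$, the same in every model, such that
$$\limsup_N\Big|\log\mathbb Ee^{S(f)}-\Omega(f^{[N]})-\sum_{j\in\mathcal S}c_L(\gamma_j,\delta_j)\Big|\le CL^{-1/100}.\tag{18}$$

### Step 5. The constant

Take the Cauchy model with $f=f_{0,\gamma,\delta}-f_{i,\gamma,\delta}$. If $e^{i\theta}=\frac{i-x}{i+x}$ and $w=\frac{i-z}{i+z}$, then
$$1-we^{-i\theta}=\frac{2i}{i+z}\cdot\frac{z-x}{i-x}.$$
So $S(f)=a\log\mathcal P(1)+b\,\overline{\log\mathcal P(1)}$, and Morris's formula gives $\mathbb Ee^{S(f)}\sim C_\beta(\gamma,\delta)N^s$.

The function $f^{[N]}$ corresponds to $z=i/(4N)$, so
$$\Omega(f^{[N]})=-s\log(1-|w|^2)=s\log N+o(1).$$
Thus (18) in this model shows that $c_L(\gamma,\delta)\to\log C_\beta(\gamma,\delta)$ as $L\to\infty$. Inserting this in (18) for model (1) proves (a).

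### Step 6. Proof of (c)

For real $\gamma_j$, the functions in (c) converge by (a) and Lemma 8. By Vitali's theorem it suffices to show that they are locally bounded. In this step $L$ is large and fixed, and constants may depend on it.

Let $u_0$ be the function of Lemma 8 with complex $\gamma_j$. Put $\xi_0=u_0/\rho$ and $h=g-\beta\pi Hu_0$. Since the $\delta_j$ are real, $\operatorname{Im}u_0$ is bounded. Choose a real $\theta\in C_c^\infty(-1,1)$ with $\theta(0)=1$, and set
$$v=\sum_j\operatorname{Im}u_0(x_j)\,\theta\big(N(x-x_j)/L\big),\qquad u=u_0-iv,\qquad\xi=u/\rho .$$
Then (8) holds with $C_0$ independent of $L$, and each $\xi(x_j)$ is real. So Brouwer's theorem again gives (13).

We claim that (9) remains valid for $\Psi=e^{\sum f(\lambda_i)}$, with $f\circ\Phi$ defined as $f^\circ+\varphi$ from Step 1. For $0\le t\le1$, let $\Phi_t$ correspond to $\operatorname{Re}\xi+it\operatorname{Im}\xi$. Let $p_t(\lambda)$ be the resulting integrand on the right of (9), including the density (1).

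Away from the hyperplanes $\lambda_i=\lambda_k$ and $\lambda_i=x_j$, we locally have $p_t=\omega(\Phi_t(\lambda))\prod_i\Phi_t'(\lambda_i)$, with $\omega$ holomorphic in the coordinates that move. Therefore
$$\partial_tp_t=\sum_i\partial_{\lambda_i}\Big(p_t\,\frac{\partial_t\Phi_t}{\Phi_t'}(\lambda_i)\Big).$$
The $i$-th bracket has compact support in $\lambda_i$. It vanishes like $|\lambda_i-\lambda_k|^\beta$ at collisions. It vanishes like $|\lambda_i-x_j|^{1+\operatorname{Re}\gamma_j}$ at $x_j$, because $\operatorname{Im}\xi(x_j)=0$. So it is absolutely continuous in $\lambda_i$, and its derivative is integrable on $\mathbb R^N$. Hence $\int p_t\,d\lambda$ does not depend on $t$, which proves the claim.

Step 1 now applies unchanged and yields (14). In that formula $f^\circ-\beta\pi Hu=F+h+i\beta\pi Hv$, and $Hv$ is real. The expectation in (14) is therefore bounded in modulus by
$$\mathbb E\exp\big(S(\operatorname{Re}F)+S(\operatorname{Re}h)+|R|\big),$$
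which is bounded by (15) and (7).

For the prefactor, $\int Fu'=O(1)$ as in Step 3, and $\int g'v=O(1)$. Also $Q(\xi)-Q(\xi_0)=O(1)$. This follows from (8) and (10), since the integrands differ only when a variable lies within $L/N$ of some $x_j$. By (12),
$$Q(\xi)-\int f^\circ u'=Q(\xi_0)+\int g'u_0+O(1)=\sum_js_j\log N+O(1).$$
All these bounds are locally uniform in $\gamma$. This proves (c). ∎

## 6. Proofs of Corollary 2 and Theorem 3

**Proof of Corollary 2.** Write $z=(w+1/w)/2$ with $|w|<1$. For $k\ge1$, the $k$-th cosine coefficient of $\log(z-\cos\theta)$ is $-2w^k/k$. Hence
$$\sigma\big(\log(z-\cdot),\log(z'-\cdot)\big)=-\tfrac2\beta\log(1-ww').\tag{19}$$
Let $\ell_j=\log|E_j+i\eta_j-\cdot|$. As the $\eta_j$ tend to 0, and for $j\ne k$,
$$\sigma(\ell_j,\ell_j)=-\tfrac1\beta\log(4\eta_j)+o(1),\qquad\sigma(\ell_j,\ell_k)\to-\tfrac1\beta\log|2(E_j-E_k)|,$$
$$\sigma(\ell_j,\log\rho)\to-\tfrac1\beta\log\big(\rho(E_j)/\bar\rho\big).$$
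Insert these in (3) with $\eta_j=1/(4\pi N\rho(E_j))$, and apply Theorem 1(a) and (c). ∎

**Proof of Theorem 3.** Put $\alpha=(\gamma^2+\delta^2)/\beta<2$ and $w_\eta(x)=e^{X_N(x+i\eta)}/\mathbb Ee^{X_N(x+i\eta)}$. Fix a nonnegative $\phi\in C_c(-1,1)$.

For fixed $\eta>0$, Lemma 4(1) and (3) show that $\int\phi w_\eta$ converges in law to its analogue for $X$. It therefore suffices to prove
$$\lim_{\eta\to0}\limsup_N\mathbb E\Big|\int\phi\,(w_0-w_\eta)\Big|=0.\tag{20}$$

By Theorem 1(b) and Lemma 8, for fixed real $t_j$,
$$\log\mathbb E\exp\sum_jt_jX_N(z_j)=-\frac\alpha2\sum_{j,k}t_jt_k\log\big(|z_j-\bar z_k|+1/N\big)+O(1).\tag{21}$$
Here at most two of the $z_j$ are real, each with $t_j=1$, and the others have height at least $L_0/N$. This is where $\gamma>-1/2$ is used.

Choose $\tau>0$ with $\vartheta=\alpha(\frac12+\tau)<1$. Define
$$\mathcal A_k(x)=\{X_N(x+ie^{-k})\le(1+\tau)\alpha k\},\qquad\mathcal A(x)=\bigcap_{k_0\le k\le\log(N/L_0)}\mathcal A_k(x).$$
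Let $\eta',\eta''\in\{0,\eta\}$. Chebyshev's inequality with exponent $\tau$ and (21) give
$$\mathbb E\big[w_{\eta'}(x)\mathbf 1_{\mathcal A_k(x)^c}\big]\le Ce^{-\alpha\tau^2k/2}.\tag{22}$$
So inserting $\mathbf 1_{\mathcal A(x)}$ in (20) costs $O(e^{-ck_0})$. The second moment of the resulting integral is the integral, against $\phi(x)\phi(y)$, of the four quantities
$$m_{\eta',\eta''}(x,y)=\mathbb E\big[w_{\eta'}(x)w_{\eta''}(y)\mathbf 1_{\mathcal A(x)}\mathbf 1_{\mathcal A(y)}\big],$$
taken with signs $+,-,-,+$.

*The region $|x-y|\le\varepsilon$.* Let $k=\lfloor-\log(|x-y|+\eta'+\eta''+L_0/N)\rfloor$. If $k<k_0$, then $m_{\eta',\eta''}\le C(k_0)$ by (21). Otherwise use
$$\mathbf 1_{\mathcal A(x)}\le\exp\big((1+\tau)\alpha k-X_N(x+ie^{-k})\big).$$
Then (21) gives
$$m_{\eta',\eta''}\le Ce^{(1+\tau)\alpha k-\alpha k/2}\le C|x-y|^{-\vartheta}.$$
So this region contributes at most $C(k_0)\varepsilon^{1-\vartheta}$.

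*The region $|x-y|>\varepsilon$.* Here $m_{\eta',\eta''}\le C(\varepsilon)$. The bound (22) remains true with an extra factor $w_{\eta''}(y)$ and a constant $C(\varepsilon)$. We may therefore drop the constraints with $k>k_1$ at a cost of $C(\varepsilon)e^{-ck_1}$.

Consider the finite vector $\big(X_N(x+ie^{-k}),X_N(y+ie^{-k})\big)_{k_0\le k\le k_1}$ under the measure $w_{\eta'}(x)w_{\eta''}(y)\,\mathbb P$. By Theorem 1(a), its Laplace transform converges to that of a finite Gaussian measure. By (3) and (19), the mass and the mean of this measure are continuous at $(\eta',\eta'')=(0,0)$. Its covariance does not depend on $(\eta',\eta'')$, and its coordinates are nondegenerate. Hence the four terms have the same limit as $N\to\infty$ and then $\eta\to0$, and they cancel.

Apply dominated convergence. Then let $k_1\to\infty$, $\varepsilon\to0$ and $k_0\to\infty$, in that order. This proves (20). ∎
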